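# Asymptotic decay and horizon instability for large defocusing waves on Kerr–Newman spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the equation $\Box_g\phi=|\phi|^{p-1}\phi$, $3\le p<5$, outside a Kerr–Newman black hole, in the whole range $a^2+e^2\le M^2$. The data are smooth, compactly supported and arbitrarily large, and they are axisymmetric if $a\ne0$. We prove pointwise decay up to the event horizon, with constants that are uniform in the extremal limit. On extremal black holes we prove that the Aretakis instability occurs for an open and dense set of such data. On every subextremal Kerr black hole we show that energy decay persists under small perturbations without symmetry.

## 1. Introduction

Our subject is the late time behavior of large real solutions of
$$\Box_g\phi=|\phi|^{p-1}\phi,\qquad 3\le p<5,\tag{1.1}$$
outside a Kerr–Newman black hole. In Boyer–Lindquist coordinates the metric is
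$$g=-\frac{\Delta}{\rho^2}(dt-a\sin^2\theta\,d\varphi)^2+\frac{\rho^2}{\Delta}dr^2+\rho^2d\theta^2+\frac{\sin^2\theta}{\rho^2}(a\,dt-R^2d\varphi)^2,$$
where $\Delta=r^2-2Mr+a^2+e^2$, $R^2=r^2+a^2$ and $\rho^2=r^2+a^2\cos^2\theta$.

Linear waves decay on every subextremal Kerr black hole, by Dafermos–Rodnianski [11] in axisymmetry and Dafermos–Rodnianski–Shlapentokh-Rothman [12] in general. For extremal Reissner–Nordström, and for extremal Kerr in axisymmetry, Aretakis [5, 6, 7] proved that waves decay while their transversal derivatives on the horizon do not. See also [1, 13, 14]. Small solutions of (1.1) on slowly rotating Kerr are studied in [20]. Nonlinear versions of the Aretakis instability have been obtained for small perturbations of extremal Reissner–Nordström [2, 3, 4].

For large data, Mei–Wei–Yang proved pointwise decay on Schwarzschild for $\frac{1+\sqrt{17}}2<p<5$ in [16], and found the sharp rates in [17]. These are the closest works to ours. They rely on the global Strichartz estimates of Marzuola–Metcalfe–Tataru–Tohaneanu [15], and through them on the redshift effect, which is absent at extremality. To our knowledge, no decay result for large solutions of (1.1) was available on a rapidly rotating or an extremal black hole.

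### 1.1 Kerr–Newman spacetimes

Assume $M>0$ and $a^2+e^2\le M^2$. The roots of $\Delta$ are $r_-\le r_+$, and the event horizon is $\{r=r_+\}$. The black hole is extremal when $r_+=r_-=M$. Put
$$w=\frac{\Delta}{R^4},\qquad n(r)=\frac{r_+}{r-r_+}+\frac{r_-}{r-r_-}.$$
Then
$$r\,\partial_r\log w=n(r)-2+4a^2R^{-2}.\tag{1.2}$$
On $(r_+,\infty)$ the right side has negative derivative and goes from $+\infty$ to $-2$. So $w$ has a single critical point $r_t$, a nondegenerate maximum. This is the trapped radius. Set
$$c=1/w(r_t),\qquad y=\operatorname{sgn}(r-r_t)\sqrt{1-cw}.$$
The function $y$ is smooth with $\partial_ry>0$. Since $\Delta<R^2$, we have $c>a^2$.

### 1.2 Foliations and energy flux

Define
$$x=\int_{r_t}^r\frac{R^2}{\Delta}dr,\qquad s=\int_{r_t}^r\frac{dr}{R^2},\qquad \tau=t-\int_0^xy\,dx,\qquad\tilde\varphi=\varphi-\int_0^x\frac{ay}{R^2}dx.$$
Thus $ds=w\,dx$, and $s$ ranges over a compact interval $[s_-,s_+]$. Its two *ends* are the event horizon and future null infinity. The coordinates $(\tau,s,\theta,\tilde\varphi)$ are regular at both. We identify each level set of $\tau$ with $\Sigma=[s_-,s_+]\times S^2$, with measure $ds\,d\omega$. We write $\nabla$ and $\Delta_\omega$ for the operators of the unit sphere, and $T=\partial_\tau=\partial_t$.

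Suppose that $a=0$ or that $\phi$ is axisymmetric. Then $u=R\phi$ solves
$$Pu=\kappa|u|^{p-1}u,\qquad \kappa=\rho^2R^{1-p},\tag{1.3}$$
where
$$\begin{aligned}P&=w^{-1}(-\partial_t^2+\partial_x^2)+\Delta_\omega+a^2\sin^2\theta\,\partial_t^2-V\\&=-A\partial_\tau^2-2y\,\partial_s\partial_\tau-y_s\partial_\tau+\partial_sw\partial_s+\Delta_\omega-V.\end{aligned}$$
Here $A=c-a^2\sin^2\theta>0$ and $V=R\,\partial_r(r\Delta R^{-3})$, and $\partial_x$ is always taken at fixed $t$. The coefficients of $P$ are smooth on $\Sigma$, and $V>0$ in the interior. The function $\kappa$ is bounded because $p\ge3$. We let $P$ act on all functions, axisymmetric or not.

We use the norm and energies
$$\|\psi[\tau]\|=\|\psi(\tau)\|_{H^1(\Sigma)}+\|\psi_\tau(\tau)\|_{L^2(\Sigma)},$$
$$E[\psi]=\frac12\int_\Sigma A\psi_\tau^2+w\psi_s^2+|\nabla\psi|^2+V\psi^2,\qquad E_k[\psi]=E[\psi]+\int_\Sigma w^{1-k/2}\psi_s^2,\quad k=0,1,2.$$
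For a solution of (1.3), $\mathcal E$ and $\mathcal E_k$ denote $E[u]$ and $E_k[u]$ with $\frac1{p+1}\int_\Sigma\kappa|u|^{p+1}$ added.

### 1.3 Statement of the main theorems

Fix $r_0>3M$. Let $\mathcal D$ be the space of smooth data $(u,Tu)|_{\tau=0}$ supported in $\{r_+\le r\le r_0\}$, axisymmetric if $a\ne0$. We give it the norm of $H^3(\Sigma)\times H^2(\Sigma)$.

**Theorem 1.** *Let $a^2+e^2\le M^2$ and $3\le p<5$. Every element of $\mathcal D$ gives a global solution of (1.1) on $\{\tau\ge0,\ r\ge r_+\}$, with the following properties.*

1. *With a constant depending only on $M$ and $p$,*
$$\sup_{\tau\geq0}\mathcal E_2(\tau)+\int_0^\infty\!\!\int_\Sigma\sqrt w\,u_s^2+y^2(u_\tau^2+|\nabla u|^2)+u^2+\kappa|u|^{p+1}\le C\mathcal E_2(0).$$
2. *For every $\epsilon>0$,*
$$\mathcal E(\tau)\le C\langle\tau\rangle^{-2+\epsilon},\qquad|\phi|\le C\,\frac{\langle\tau\rangle^{-1+\epsilon}}{R\,(\sqrt w+\langle\tau\rangle^{-1})^{1/2}}.$$
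*Here $C$ depends on $M,p,r_0,\epsilon$ and a bound for the norm of the data, but not on $a$ or $e$.*
3. *In the subextremal case $|\phi|\le C\langle\tau\rangle^{-1+\epsilon}$ on $\{r_+\le r\le r_0\}$, where $C$ may also depend on $a$ and $e$.*

Let $v=t+x$, and let $Y=\partial_r$ in the ingoing coordinates $(v,r)$. A bar denotes the mean over a sphere of the horizon.

**Theorem 2.** *Let $a^2+e^2=M^2$ and $R_+^2=M^2+a^2$. For every element of $\mathcal D$ there is a number $H_\infty$ such that, along the horizon,*
$$\phi\to0,\qquad\overline{Y\phi}\to\frac{H_\infty}{2R_+^2},\qquad\frac1v\,\overline{Y^2\phi}\to-\frac{H_\infty}{2R_+^4}\qquad\text{as }v\to\infty.$$
*The set $\{H_\infty\ne0\}$ is open in $\mathcal D$ and dense even in the $C^\infty$ topology.*

Let $\widetilde{\mathcal D}$ be defined like $\mathcal D$ but with no symmetry assumption. Put
$$\widetilde E[\psi]=\int_\Sigma\psi_\tau^2+R^{-2}\psi_s^2+|\nabla\psi|^2+\psi^2.$$
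This energy does not degenerate at the horizon.

**Theorem 3.** *Let $e=0$ and $|a|<M$. Every element of $\mathcal D$ has a neighborhood in $\widetilde{\mathcal D}$ on which the solutions of (1.1) are global and satisfy $\widetilde E[R\phi](\tau)\le C\langle\tau\rangle^{-2}$.*

**Remark 1.1.** For $a=0$, and in particular on extremal Reissner–Nordström, Theorems 1 and 2 assume neither symmetry nor smallness.

**Remark 1.2.** The rate in Theorem 1(2) is $\tau^{-1+\epsilon}$ at fixed $r>r_+$ and $\tau^{-1/2+\epsilon}$ on the horizon. We do not claim that it is sharp. On Schwarzschild, [16, 17] give more than we do.

**Remark 1.3.** We do not treat $p=5$. Nor do we treat rotating black holes with large data far from axisymmetry, where the energy has no sign.

### 1.4 Comments on the proof

We first prove a Morawetz estimate for the nonlinear equation. The multiplier follows the piecewise construction of Stogin [18], which Giorgi–Wan [14] adapted to extremal Kerr. We move its junction to large $r$ and flatten it near the horizon. This gives one bounded multiplier for all $(a,e)$, for which the nonlinear term also has a sign.

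Next we apply weighted multipliers at both ends of $\Sigma$. They combine the $r$-weighted estimates of Dafermos–Rodnianski [10] with the horizon estimates of Aretakis [5]. They bound $\|u[\tau]\|$ without a redshift.

The main step replaces global Strichartz estimates. Since $\Sigma$ is compact and $p<5$, local Strichartz estimates show that higher energies grow at most polynomially. As in [16], polynomial growth is harmless against a logarithmic loss at the trapped set. We obtain, roughly,
$$\mathcal E(\tau)^{1/2}\lesssim\tau^{-1+\epsilon}\Big(1+\int_0^\tau\|Pu\|_{L^2}\Big).$$
The Morawetz estimate makes the integral sublinear in $\tau$, which gives some polynomial decay. An anisotropic Sobolev inequality shows that $Pu$ is almost quadratic in $\mathcal E^{1/2}$, even near the ends, where $\mathcal E$ degenerates. Finitely many iterations then give the full rate.

Up to Section 3.2, and in linear estimates, implicit constants depend only on $M$ and $p$. Afterwards they may also depend on $r_0$, $\epsilon$ and a bound for the norm of the data. All constructions vary continuously over the compact disc $a^2+e^2\le M^2$, so the constants are independent of $(a,e)$ unless we say otherwise. The number $\epsilon>0$ is arbitrarily small and may change from line to line.

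## 2. Vector field method and Strichartz estimates

Near an end let $\sigma=|s-s_\pm|$. Then $w\simeq\sigma(\sigma+\varkappa)$ and $w_\sigma\simeq\sigma+\varkappa$, where $\varkappa=r_+-r_-$ at the horizon and $\varkappa=0$ at infinity. Consequently
$$w\gtrsim\sigma^2,\qquad(\sqrt w)_\sigma\gtrsim1,\qquad w\lesssim\langle x\rangle^{-2},\qquad\kappa_\sigma\ge-C\kappa.\tag{2.1}$$
The last bound uses $p\ge3$. Hardy's inequality in $x$ along a slice gives
$$\|\psi\|_{L^2(\Sigma)}^2\lesssim\int\langle x\rangle^{-2}\psi^2\,dx\,d\omega\lesssim E[\psi].\tag{2.2}$$
In particular $E_2[\psi]\simeq\|\psi[\tau]\|^2$.

Let $J\subset[s_-,s_+]$ be an interval of length $\simeq1$. On $J\times S^2$, the anisotropic Sobolev inequality and the fundamental theorem of calculus give
$$\|\psi\|_{L^6}^3\lesssim(\|\psi_s\|_2+\|\psi\|_2)(\|\nabla\psi\|_2+\|\psi\|_2)^2,\qquad\sup_J\|\psi\|_{L^4(S^2)}^4\lesssim(\|\psi_s\|_2+\|\psi\|_2)\|\psi\|_{L^6}^3.\tag{2.3}$$
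We take either the whole interval, or an interval containing $s$ on which $w\gtrsim w(s)$. This yields
$$\|\psi\|_{L^6(\Sigma)}^3\lesssim\|\psi[\tau]\|\,E[\psi],\tag{2.4}$$
$$\|\psi(\tau,s,\cdot)\|_{L^4(S^2)}^2\lesssim E[\psi]^{1/2}\min\big\{\|\psi[\tau]\|,\ w(s)^{-1/2}E[\psi]^{1/2}\big\}.\tag{2.5}$$

The operator $P$ is a wave operator with smooth coefficients and spacelike slices. Its two boundaries are null, and no signal enters through them. We may therefore extend $P$ and the data across the boundaries and use the local Strichartz estimates for smooth metrics (see [19]). On a unit interval $I$ starting at $\tau_0$ they read
$$\sup_I\|\psi[\tau]\|+\|\psi\|_{L^qL^m(I)}\lesssim_m\|\psi[\tau_0]\|+\|P\psi\|_{L^1L^2(I)},\qquad\frac1q+\frac3m=\frac12,\quad6\le m<\infty.\tag{2.6}$$
Since $p<5$, a contraction in $L^pL^{2p}$ solves (1.3) for a time depending only on $\|u[\tau_0]\|$. The function $|u|^{p-1}u$ is $C^3$. Regularity under $T$ and the rotations persists by difference quotients, and $H^4$ regularity persists on bounded ranges of $r$.

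To treat the linear and nonlinear equations together, we consider
$$P\psi=\nu\kappa|\psi|^{p-1}\psi,\qquad\nu\in\{0,1\},\tag{2.7}$$
and include the potential term in $\mathcal E$ and $\mathcal E_k$ with the factor $\nu$. The multiplier $\psi_\tau$ gives
$$\mathcal E(\tau_2)+\sum_\pm\int_{\tau_1}^{\tau_2}\!\!\int_{s=s_\pm}\psi_\tau^2=\mathcal E(\tau_1).\tag{2.8}$$

We compute multiplier identities for smooth functions. The resulting inequalities extend to finite energy solutions of $P\psi=f\in L^1L^2$ by density and Fatou's lemma. The nonlinear term can then be integrated by parts, because $|\psi|^p|\partial\psi|\in L^1$ and $\kappa_s\in L^1_sL^\infty_\omega$.

## 3. Rough estimates for the scalar field

### 3.1 The integrated local energy decay estimate

**Proposition 3.1.** *For every $X>0$, solutions of (2.7) satisfy*
$$\int_{\tau_1}^{\tau_2}\!\!\int_{|x|\le X}\psi_x^2+x^2(\psi_t^2+|\nabla\psi|^2)+\psi^2+\nu|\psi|^{p+1}\le C_X\,\mathcal E(\tau_1).$$

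*Proof.* Given functions $W(x)$ and $m(x)$, put
$$U=\int_0^xR^2W\,dx,\qquad F=R^{-2}U,$$
so that $W=F_x+2rwF$. Write $\phi=\psi/R$ and $B=1-a^2w\sin^2\theta$. Multiply (2.7) by $-w(F\psi_x+\frac12F_x\psi)$ and integrate over spheres. This gives $\partial_tJ^t+\partial_xJ^x+K=0$, where
$$J^t=B\psi_t(F\psi_x+\tfrac12F_x\psi),$$
$$J^x=-\frac F2\Big(B\psi_t^2+\psi_x^2-w|\nabla\psi|^2-wV\psi^2-\frac{2\nu w\kappa}{p+1}|\psi|^{p+1}\Big)-\frac{F_x}2\psi\psi_x+\Big(\frac{F_{xx}}4+rwF_x-\frac m{R^2}\Big)\psi^2,$$
$$K=R^2F_x\phi_x^2+2m\phi\phi_x+\Theta\phi^2-\frac{Fw_x}2\big(|\nabla\psi|^2+a^2\sin^2\theta\,\psi_t^2\big)+\frac{\nu R^2N}{p+1}|\phi|^{p+1},$$
and
$$\Theta=m_x-\tfrac14(R^2W_x)_x,\qquad N=\tfrac{p-1}2Ww\rho^2-F(w\rho^2)_x.$$
In this proof a prime denotes $\partial_r$.

*The choice of $W$.* We first show that
$$(rw)'<0\qquad\text{for }r\ge2r_t.\tag{3.1}$$
The function $rn(r)$ is strictly decreasing. So for such $r$, (1.2) gives $n(r)<\frac12n(r_t)=1-2a^2/R(r_t)^2$. Also $R^2\ge2R(r_t)^2$, since $r_t\ge|a|$. Hence the right side of (1.2) is less than $-1$, which is (3.1).

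At infinity $\Delta(rw)'$ is a smooth function of $1/r$, equal to $-1+6M/r+O(r^{-2})$. Fix $r_*>2r_t$ such that it has negative derivative for $r\ge r_*$, and let $x_*=x(r_*)$. For a large constant $L$, set
$$W=\frac{L^2}{x^2}\ \ (x\le-L),\qquad W=1\ \ (-L\le x\le x_*),\qquad W=\frac{rw}{r_*w(r_*)}\ \ (x\ge x_*).$$
Then $F$ has the sign of $x$, and $-Fw_x\gtrsim x^2$ on compact sets.

*The signs of $F_x$ and $N$.* For $x\le0$ we have $F\le0$ and $(w\rho^2)_x\ge0$. Thus $F_x\ge W$ and $N>0$ there.

For $x>0$ we have $U'=W/w$ and
$$F_x=\frac{2rw}{R^2}D,\qquad D=\frac{R^2W}{2rw}-U,\qquad D'=R^2\Big(\frac W{2rw}\Big)'.$$
As $p\ge3$, the inequality $N>0$ follows from
$$wU\,(\log w\rho^2)'<W.\tag{3.2}$$
If $r_t<r\le2r_t$, then $wU<r-r_t\le r/2$ and $(\log w\rho^2)'<2/r$. This gives $D>0$ and (3.2).

If $r\ge2r_t$, then $D'\ge0$ by (3.1), so $D>0$ again. Hence $wU<R^2W/(2r)\le rW$. Since (3.1) also gives $(\log w\rho^2)'<1/r$, (3.2) holds here too.

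*The choice of $m$.* We need $\Theta>m^2/(R^2F_x)$ on each open piece below, and nonnegative point masses of $\Theta$ at the junctions.

- On $x<-L$ take $m=R^2L^2|x|^{-3}$. Then $\Theta=\frac12m_x\ge\frac32R^2L^2x^{-4}$, while $m^2/(R^2F_x)\le R^2L^2x^{-4}$.
- On $-L<x<0$ take $m=R^2/(L-x)$. Then $\Theta=m_x>m^2/R^2$, and $F_x\ge1$. At $x=-L$ the jumps of $m$ and of $\frac14R^2W_x$ both equal $-R^2/(2L)$, so $\Theta$ has no point mass.
- On $0\le x<x_*$ take $m=(R(r_t)^2+x)/L$. Here $F$ does not depend on $L$. Since $\Theta=1/L$ and $m^2=O(L^{-2})$, the inequality holds for large $L$.
- On $x>x_*$ take $m=0$. Then $\Theta>0$, by the choice of $r_*$ and the identity $R^2W_x=\Delta W'$. The point mass at $x_*$ is $-\frac14\Delta W'(r_*+)-O(1/L)$, which is positive for large $L$.

Thus $K\ge0$. On compact sets, $K$ controls all the terms in the proposition except $x^2\psi_t^2$.

*Boundary terms.* The function $D$ is constant for $x\ge x_*$. Together with (2.1), this gives $|F|\lesssim1$ and $|F_x|+|F_{xx}|+|m|R^{-2}\lesssim\langle x\rangle^{-2}$. At the ends $J^x$ tends to $-F\psi_\tau^2$, which (2.8) controls.

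The flux through a slice is $\int(J^t-yJ^x)\,dx\,d\omega$. Put $\Psi=\psi_x+y\psi_t=w\psi_s$ and note that $B-y^2=wA$. The terms containing $\psi_t$ or $\psi_x$ are
$$F\Big(\frac y2\Psi^2+wA\psi_t\Psi-\frac y2wA\psi_t^2\Big)+\frac{F_x}2\psi\,(wA\psi_t+y\Psi).$$
By (2.2), the whole flux is $O(\mathcal E)$.

Finally, multiply (2.7) by $wx^2\chi(x)\psi$, with $\chi$ a compactly supported cutoff. Since $B\gtrsim1$, this bounds $\iint x^2\chi\psi_t^2$ by terms already controlled. ∎

### 3.2 The weighted energy estimate

**Proposition 3.2.** *For $k=1,2$, solutions of (2.7) satisfy*
$$\mathcal E_k(\tau_2)+\int_{\tau_1}^{\tau_2}\!\!\int_\Sigma w^{\frac{3-k}2}\psi_s^2+y^2(\psi_\tau^2+|\nabla\psi|^2)+\psi^2+\nu\kappa|\psi|^{p+1}\lesssim\mathcal E_k(\tau_1).$$

*Proof.* By (2.8) and Proposition 3.1, it suffices to work near an end. Let a prime now denote $\partial_\sigma$, and put $\eta=\sqrt{1-cw}$. At either end,
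$$P=-A\partial_\tau^2+2\eta\,\partial_\sigma\partial_\tau+\eta'\partial_\tau+\partial_\sigma w\partial_\sigma+\Delta_\omega-V.$$
Let $\mathbf e$ be the density of $\mathcal E$, and let $h(\sigma)\ge0$ be supported near the end. The multiplier $h(\psi_\sigma-b\psi_\tau)$ gives
$$\frac d{d\tau}\int_\Sigma h\big(\eta\psi_\sigma^2-A\psi_\tau\psi_\sigma+b\,\mathbf e\big)+\int_\Sigma K_h+h(0)\int_{\sigma=0}\mathcal B=0,\tag{3.3}$$
where
$$\mathcal B=(b-\tfrac A2)\psi_\tau^2+\tfrac12|\nabla\psi|^2+\tfrac V2\psi^2+\tfrac{\nu\kappa}{p+1}|\psi|^{p+1},$$
$$\begin{aligned}K_h={}&\tfrac12(hw'-h'w)\psi_\sigma^2+h'\big(\tfrac12|\nabla\psi|^2+(b\eta-\tfrac A2)\psi_\tau^2\big)+(h\eta'+bh'w)\psi_\tau\psi_\sigma\\&+\tfrac12(hV)'\psi^2+\tfrac{\nu(h\kappa)'}{p+1}|\psi|^{p+1}.\end{aligned}$$
Fix $b$ large. Then $\mathcal B\ge0$, and the first integrand in (3.3) is comparable to $h(\psi_\sigma^2+\mathbf e)$. Let $\chi$ equal $1$ for $\sigma\le\sigma_0$ and vanish for $\sigma\ge2\sigma_0$, with $\sigma_0$ small. Proposition 3.1 controls all spacetime terms in $\sigma_0\le\sigma\le2\sigma_0$.

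Take $h=\chi\sqrt w$. For $\sigma\le\sigma_0$ we have $hw'-h'w=h'w$, $|h\eta'|\lesssim h'w$ and $h'\gtrsim1$. Since $w$ is small there, (2.1) gives
$$K_h\ge c_1h'\big(w\psi_\sigma^2+|\nabla\psi|^2+\psi_\tau^2+\nu\kappa|\psi|^{p+1}\big)-Ch\psi^2$$
for some $c_1>0$. Hardy's inequality bounds $\int_0^{\sigma_0}\psi^2$ by $C\int_0^{\sigma_0}\sigma^2\psi_\sigma^2$ plus terms in $\sigma_0\le\sigma\le2\sigma_0$. As $\sigma^2\lesssim w$ and $h$ is small, the last term in $K_h$ is absorbed. This proves the case $k=1$.

Now take $h=\chi$. For $\sigma\le\sigma_0$,
$$K_h\ge\tfrac14w'\psi_\sigma^2-C\big(\psi_\tau^2+\psi^2+\nu\kappa|\psi|^{p+1}\big).\tag{3.4}$$
We have $w'\gtrsim\sqrt w$, and the case $k=1$ controls the negative terms. This proves the case $k=2$. ∎

With $\nu=1$, the proposition gives global existence and Theorem 1(1). With $\nu=0$, Duhamel's formula gives
$$\|\psi[\tau]\|+\|\psi\|_{L^2L^2([0,\tau])}\lesssim\|\psi[0]\|+\|P\psi\|_{L^1L^2([0,\tau])}.\tag{3.5}$$

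### 3.3 Polynomial bounds for the derivatives

From now on $u$ is the solution in Theorem 1. Let $I_j=[j,j+1]$, and write $|f|_j=\|f\|_{L^1L^2(I_j)}$. Set
$$\alpha=\min\{\tfrac1{10},\,5-p\}.$$

**Lemma 3.3.** *With $1/q=1/3-\alpha/12$,*
$$\big\||u|^{p-1}\big\|_{L^1L^q(I_j)}\lesssim\mathcal E(j)^{\frac{2-\alpha}3}.\tag{3.6}$$
*Consequently, for every $\psi$,*
$$\big||u|^{p-1}\psi\big|_j\lesssim\mathcal E(j)^{\frac{2-\alpha}3}\sup_{I_j}\|\psi\|_{L^2}^{\alpha/4}\|\psi\|_{L^6}^{1-\alpha/4}.\tag{3.7}$$

*Proof.* We know that $\|u[\tau]\|\lesssim1$. By (2.4), $\|u\|_{L^6}\lesssim\mathcal E^{1/3}$. The local theory and (2.6) give $\|u\|_{L^2L^m(I_j)}\lesssim_m1$ for every finite $m$.

Write $|u|^{p-1}=|u|^{2-\alpha}|u|^{p-3+\alpha}$. Put the first factor in $L^\infty L^{6/(2-\alpha)}$. Put the second in $L^1L^{12/\alpha}$, which is possible because $p-3+\alpha\le2$. This proves (3.6). Hölder's inequality and interpolation give (3.7). ∎

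Let $Z$ be $T$ or a rotation field $\Omega$ of $S^2$. Then $PZu=f_Z$, where
$$f_T=p\kappa|u|^{p-1}Tu,\qquad f_\Omega=p\kappa|u|^{p-1}\Omega u+(\Omega\kappa)|u|^{p-1}u+(\Omega A)T^2u.$$
Put $G_Z(\ell)=1+\sup_{[0,\ell]}\|Zu[\tau]\|$ for integers $\ell\ge1$. Since $\|Zu\|_{L^2}\lesssim1$, (3.5) and (3.7) give
$$G_Z(\ell)\lesssim1+G_Z(\ell)^{1-\alpha/4}\sum_{j<\ell}\mathcal E(j)^{\frac{2-\alpha}3}+\mathbf 1_{Z=\Omega}\int_0^\ell\|T^2u\|_{L^2}\,d\tau.\tag{3.8}$$

**Lemma 3.4.** *For $\psi=u$, $Tu$ and $\Omega u$, the quantities $|P\psi|_j$ and $|TP\psi|_j$ grow at most polynomially in $j$.*

*Proof.* By (3.8), first $G_T$ and then $G_\Omega$ grow at most polynomially. By (2.5) and the embedding $W^{1,4}(S^2)\subset L^\infty$, so does $\|u\|_{L^\infty}$. This handles $Pu$, $f_T$ and $f_\Omega$. Next,
$$|Tf_Z|\lesssim|u|^{p-1}(|TZu|+|Tu|)+|u|^{p-2}|Tu||Zu|+\mathbf 1_{Z=\Omega}|T^3u|.$$
For $Z=T$ the right side has polynomially bounded $L^2$ norm. By (3.5), $\|T^2u[\tau]\|$ is then polynomially bounded. This controls $T^3u$ and settles the case $Z=\Omega$. ∎

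## 4. Energy flux decay

**Proposition 4.1.** *We have $\mathcal E(\tau)\lesssim\langle\tau\rangle^{-2+\epsilon}$.*

The proof needs three linear lemmas. The first is the classical estimate at the top of a potential barrier (compare [8, 15]). We include a proof.

**Lemma 4.2.** *Let $\xi\in\mathbb R$ and $\lambda\ge0$. Let $z\in H^2(\mathbb R_x)$ be supported in $[-1,1]$, and put $G=z_{xx}+(\xi^2-\lambda w)z$. Then*
$$(\xi^2+\lambda)\|z\|^2\lesssim\log^2(2+|\xi|)\,\|G\|^2,$$
*where the norms are those of $L^2(dx)$.*

*Proof.* We may take $z$ real. Put $k=\sqrt{\lambda/c}$ and $\mu=\xi^2-k^2$, so that
$$Q:=\xi^2-\lambda w=k^2y^2+\mu.$$
On $[-1,1]$ we have $y\simeq x$ and $y_x\simeq1$. For a large constant $C_0$, let
$$\delta=C_0\frac{(1+k+|\mu|)^{1/2}}{1+k},\qquad\delta_1=\min\{\delta,1\}.$$

Suppose first that $z$ is supported in $|x|\le2\delta$. Put $S^2=\|z_x\|^2+k^2\|xz\|^2$. The Heisenberg and Poincaré inequalities give $(1+k)\|z\|^2\lesssim S^2$, and hence $\|z\|\lesssim\delta_1S$. Pairing the equation with $xz_x+\frac12z$ gives
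$$S^2\lesssim\int z_x^2+\tfrac12xQ_xz^2\lesssim\delta_1S\|G\|.$$
Pairing it with $z$ gives $|\mu|\|z\|^2\lesssim S^2+\|G\|\|z\|$. Thus $(1+k+|\mu|)\|z\|^2\lesssim\delta_1^2\|G\|^2$. By the choice of $\delta$, this implies
$$(k^2+|\mu|)\|z\|^2\lesssim\|G\|^2.\tag{4.1}$$
This proves the lemma when $\delta\ge\frac12$.

If $\delta<\frac12$, then $k\simeq|\xi|$ is large, and $Q\simeq k^2x^2$ on $\delta\le|x|\le1$. On this set we use the Liouville–Green variables $Q^{1/4}z$ and $\int Q^{1/2}dx$. The error in that transformation has total size
$$\int_{\delta\le|x|\le1}|Q^{-1/4}(Q^{-1/4})_{xx}|\,dx\lesssim(k\delta^2)^{-1}\lesssim1.$$
The Cauchy data of $z$ vanish at $x=\pm1$. So Gronwall's inequality gives
$$Q^{1/4}|z|+Q^{-1/4}|z_x|\lesssim\int_{\delta\le|x|\le1}Q^{-1/4}|G|\lesssim(k^{-1}\log k)^{1/2}\|G\|.$$
In other words,
$$k^2z^2+x^{-2}z_x^2\lesssim|x|^{-1}\log k\,\|G\|^2\qquad(\delta\le|x|\le1).$$
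Integration gives the required bound on $|x|\ge\delta$. For $|x|\le\delta$, apply (4.1) to $\chi(x/\delta)z$, where $\chi=1$ on $[-1,1]$ and $\operatorname{supp}\chi\subset[-2,2]$. Since $\delta^{-2}\lesssim k$, the last display bounds the commutator terms by $C(\log k)^{1/2}\|G\|$. ∎

**Lemma 4.3.** *If $P\psi=0$, then for all $\Lambda\ge2$ and $\tau\ge0$,*
$$E[\psi](\tau)^{1/2}\lesssim\frac{\log^2\Lambda}{\langle\tau\rangle}\|\psi[0]\|+\Lambda^{-1/3}\|T\psi[0]\|.$$

*Proof.* Let $z=\chi(x)\zeta(\tau-\tau_1)\psi$. Here $\chi$ is supported in $[-1,1]$ and equals $1$ near $0$, while $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. Put $G=w(P+V)z$. Proposition 3.1 and (2.8), applied to $\psi$ and $T\psi$, show that $z\in L^2$ and that
$$\|G\|_{L^2}^2\lesssim E[\psi](\tau_1),\qquad\|G_t\|_{L^2}^2\lesssim E[\psi](\tau_1)+E[T\psi](0).$$

Take the Fourier transform in $t$, with dual variable $\xi$. For each $\xi$, expand in eigenfunctions of $-\Delta_\omega+a^2\xi^2\sin^2\theta$. This operator is self-adjoint and dominates $-\Delta_\omega$. Each coefficient solves the equation in Lemma 4.2. Since $\log^2(2+|\xi|)\lesssim\log^2\Lambda+\xi^2/\Lambda$, Plancherel's theorem gives
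$$\|z_t\|_{L^2}^2+\|\nabla z\|_{L^2}^2\lesssim\log^2\Lambda\;E[\psi](\tau_1)+\Lambda^{-1}E[T\psi](0).$$
These are exactly the terms that degenerate in Proposition 3.2. Hence
$$\int_{\tau_1}^\infty E_{k-1}[\psi]\,d\tau\lesssim\log^2\Lambda\;E_k[\psi](\tau_1)+\Lambda^{-1}E[T\psi](0),\qquad k=1,2.$$
Both $E_0$ and $E_1$ are nonincreasing up to a constant. Use the case $k=2$ to bound $E_1(\tau/2)$, and then the case $k=1$ with $\tau_1=\tau/2$. For $\tau\ge1$ this gives
$$E[\psi](\tau)\lesssim\tau^{-2}\log^4\Lambda\,\|\psi[0]\|^2+\Lambda^{-1}\log^2\Lambda\,\|T\psi[0]\|^2.$$
For $\tau\le1$ use (2.8). ∎

**Lemma 4.4.** *Suppose that $\|\psi[0]\|+\|T\psi[0]\|\lesssim1$, and that $|P\psi|_j+|TP\psi|_j$ grows at most polynomially. Then*
$$E[\psi](\tau)^{1/2}\lesssim\langle\tau\rangle^\epsilon\Big(\frac1{\langle\tau\rangle}+\sum_{0\le j\le\tau+1}\frac{|P\psi|_j}{\langle\tau-j\rangle}\Big).$$

*Proof.* Take a smooth partition of unity $\zeta_j(\tau)$, $j\ge0$, with $\zeta_j$ supported in $(j-1,j+1)$ and $\zeta_0=1$ near $0$. Write $\psi=\sum\psi_j$, where $P\psi_j=\zeta_jP\psi$. Let $\psi_0$ carry the data of $\psi$, and let the other pieces have zero data.

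By (3.5), $\|\psi_j[\tau]\|\lesssim|P\psi|_{j-1}+|P\psi|_j$ for $j\ge1$, and $\|\psi_0[\tau]\|\lesssim1$. Moreover $\|T\psi_j[\tau]\|$ is bounded by a fixed power of $\langle j\rangle$. After time $j+1$ the function $\psi_j$ solves the homogeneous equation. Apply Lemma 4.3 from that time, with $\Lambda$ a large fixed power of $2+\tau$, and sum over $j$. For the pieces with $j>\tau-1$ use (3.5). ∎

*Proof of Proposition 4.1.* By (2.4) we have $\int\kappa|u|^{p+1}\lesssim E[u]^{(p+1)/3}\lesssim E[u]$, so $\mathcal E\simeq E[u]$. By Lemma 3.4, Lemma 4.4 applies to $u$ and gives
$$\mathcal E(\tau)^{1/2}\lesssim\langle\tau\rangle^\epsilon\Big(\frac1{\langle\tau\rangle}+\sum_{j\le\tau+1}\frac{|Pu|_j}{\langle\tau-j\rangle}\Big).\tag{4.2}$$

Since $\|u_\tau\|_{L^2}\lesssim1$, we have $\sup_{I_j}\|u\|_{L^2}^2\lesssim\|u\|_{L^2L^2(I_j)}$. So (3.7) gives $|Pu|_j\lesssim\|u\|_{L^2L^2(I_j)}^{\alpha/8}$. Theorem 1(1) and Hölder's inequality then yield
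$$\sum_{j\le\ell}|Pu|_j\lesssim\ell^{1-\alpha/16}.$$
Integrate (4.2) over $[\ell/2,\ell]$ and use that $\mathcal E$ is nonincreasing. We obtain $\mathcal E(\ell)^{1/2}\lesssim\ell^{-\alpha/16+\epsilon}$.

On the other hand, (3.7), (2.2) and (2.4) give
$$|Pu|_j\lesssim\mathcal E(j)^{1-7\alpha/24}\lesssim\mathcal E(j)^{9/10}.$$
Hence (4.2) improves any bound $\mathcal E^{1/2}\lesssim\langle\tau\rangle^{-\beta}$, with $\beta>0$, to one with exponent $\min\{9\beta/5,1\}-\epsilon$. After finitely many steps the exponent is $1-\epsilon$. ∎

## 5. Higher order energy estimates

**Proposition 5.1.** *We have*
$$\|Tu[\tau]\|\lesssim1,\qquad\|\Omega u[\tau]\|\lesssim\langle\tau\rangle^\epsilon,\qquad E[Tu]+E[\Omega u]\lesssim\langle\tau\rangle^{-2+\epsilon}.$$

*Proof.* Since $\alpha\le\frac1{10}$, Proposition 4.1 gives
$$\mathcal E(j)^{\frac{2-\alpha}3}\lesssim\langle j\rangle^{-6/5}.\tag{5.1}$$
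So the sum in (3.8) is bounded, and $G_T\lesssim1$. Then $|f_T|_j\lesssim\langle j\rangle^{-6/5}$, and Lemma 4.4 gives the decay of $E[Tu]$.

In particular $\|T^2u\|_{L^2}\lesssim\langle\tau\rangle^{-1+\epsilon}$. Now (3.8) gives $G_\Omega(\ell)\lesssim\ell^\epsilon$, and so $|f_\Omega|_j\lesssim\langle j\rangle^{-1+\epsilon}$. A second use of Lemma 4.4 gives the decay of $E[\Omega u]$. ∎

## 6. Pointwise decay estimates for the solution

Insert Propositions 4.1 and 5.1 in (2.5). For $\psi=u$, $Tu$ and $\Omega u$ we get
$$\|\psi(\tau,s,\cdot)\|_{L^4(S^2)}\lesssim\langle\tau\rangle^{-1+\epsilon}\big(\sqrt w+\langle\tau\rangle^{-1}\big)^{-1/2}.\tag{6.1}$$
The embedding $W^{1,4}(S^2)\subset L^\infty$ proves Theorem 1(2).

For part (3) we use the redshift [9]. At a subextremal horizon $w'\gtrsim r_+-r_->0$ in (3.4). Apply (3.3) there with $\nu=0$ and $h=\chi$, keeping the source $P\psi$. If $\mathcal N$ denotes the first integral in (3.3), then
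$$\frac{d\mathcal N}{d\tau}+c_2\mathcal N\le C\big(E[\psi]+\|P\psi\|_{L^2}^2\big),\qquad c_2>0.$$
For $\psi=u$ and $\psi=\Omega u$, the right side is $O(\langle\tau\rangle^{-2+\epsilon})$. This follows from the energy decay and the bound $|u|\lesssim1$. Hence $\mathcal N$ decays at the same rate, and (2.3) on an interval adjacent to the horizon gives part (3). This completes the proof of Theorem 1. ∎

We will need one more bound. By (6.1), Proposition 5.1 and (2.4),
$$\|PT^2u\|_{L^2}\lesssim\|u\|_\infty^{p-1}\|T^2u\|_{L^2}+\|u\|_\infty^{p-2}\|Tu\|_{L^6}^2\lesssim\langle\tau\rangle^{-11/6+\epsilon}.$$
Therefore (3.5) gives
$$\|T^2u[\tau]\|\lesssim1.\tag{6.2}$$

## 7. Instability of extremal horizons

We prove Theorem 2. In ingoing coordinates the equation is
$$a^2\sin^2\theta\,T^2\phi+2R^2TY\phi+2rT\phi+Y(\Delta Y\phi)+\Delta_\omega\phi=\rho^2|\phi|^{p-1}\phi.\tag{7.1}$$
On the horizon $\Delta=\partial_r\Delta=0$, and $v-\tau$ is constant. By (6.1) and (6.2), along the horizon we have
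$$\|\phi\|_{L^\infty(S^2)}+\|\phi\|_{H^1(S^2)}+\|T\phi\|_{L^2(S^2)}\lesssim\langle v\rangle^{-1/2+\epsilon},\qquad\|T^2\phi\|_{L^2(S^2)}\lesssim1.\tag{7.2}$$

*The first derivative.* The Aretakis charge [7] is
$$H=2R_+^2\overline{Y\phi}+2M\overline\phi+a^2\overline{\sin^2\theta\,T\phi}.$$
By (7.1), $\partial_vH=\overline{\rho^2|\phi|^{p-1}\phi}$, which is integrable by (7.2). So $H$ has a limit
$$H_\infty=H|_{\tau=0}+\mathcal I,\qquad\mathcal I=\int_0^\infty\overline{\rho^2|\phi|^{p-1}\phi}\;d\tau,\tag{7.3}$$
and $\overline{Y\phi}\to H_\infty/(2R_+^2)$.

*The second derivative.* Apply $Y$ to (7.1) and take the mean on the horizon:
$$\partial_v\Big(2R_+^2\overline{Y^2\phi}+a^2\overline{\sin^2\theta\,TY\phi}+6M\overline{Y\phi}+2\overline\phi\Big)=-2\overline{Y\phi}+2M\overline{|\phi|^{p-1}\phi}+p\,\overline{\rho^2|\phi|^{p-1}Y\phi}.\tag{7.4}$$
Testing (7.1) against $\sin^2\theta$ and using (7.2) shows that $\overline{\sin^2\theta\,TY\phi}$ is bounded.

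Integrating (7.1) in $v$ gives $\|Y\phi\|_{H^{-1}(S^2)}\lesssim\langle v\rangle^{1/2+\epsilon}$. Since $p\ge3$, we also have $\|\rho^2|\phi|^{p-1}\|_{H^1(S^2)}\lesssim\langle v\rangle^{-1+\epsilon}$. Thus the last two terms in (7.4) tend to zero. Integrating (7.4) and dividing by $v$ gives the stated limit of $\overline{Y^2\phi}/v$.

*Genericity.* Let $u$ and $\tilde u$ come from a bounded subset of $\mathcal D$, and put $\psi=\tilde u-u$. Then $|P\psi|\lesssim(|u|^{p-1}+|\tilde u|^{p-1})|\psi|$. By (3.6) and (5.1), the factor in parentheses is bounded in $L^1L^3([0,\infty))$. So (3.5) and Gronwall's inequality give
$$\sup_\tau\|\psi[\tau]\|+\|\psi\|_{L^2L^2([0,\infty))}\lesssim\|\psi[0]\|.$$
On the horizon $\|\psi\|_{L^2(S^2)}^2\lesssim\|\psi\|_{L^2(\Sigma)}\|\psi\|_{H^1(\Sigma)}$. Hence the trace of $\psi$ has norm $O(\|\psi[0]\|)$ in $L^4_\tau L^2(S^2)$. By (7.2), $|u|^{p-1}$ and $|\tilde u|^{p-1}$ are bounded in $L^{4/3}_\tau L^\infty(S^2)$ there. It follows that
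$$|\tilde{\mathcal I}-\mathcal I|\le C_1\|\psi[0]\|,\tag{7.5}$$
with $C_1$ uniform on bounded subsets of $\mathcal D$. The first term in (7.3) is a continuous linear functional on $\mathcal D$. So $H_\infty$ is continuous, and $\{H_\infty\ne0\}$ is open.

Now let $d\in\mathcal D$, and let $C_1$ be the constant for the unit ball around $d$. Let $d_\delta$ be the data
$$\phi=\frac{r-M}{2R_+^2}\,\chi\Big(\frac{r-M}\delta\Big),\qquad T\phi=0,$$
where $\chi$ is a cutoff equal to $1$ near $0$. These data have $H|_{\tau=0}=1$, and their $H^1\times L^2$ norm is $O(\delta^{1/2})$. Fix $\delta$ so that this norm is at most $1/(2C_1)$. For all sufficiently small $\lambda$, (7.3) and (7.5) give
$$|H_\infty(d+\lambda d_\delta)-H_\infty(d)-\lambda|\le|\lambda|/2.$$
If $H_\infty(d)=0$, then $H_\infty(d+\lambda d_\delta)\ne0$ for all small $\lambda\ne0$. This proves density. ∎

## 8. Perturbations without symmetry

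We prove Theorem 3. Constants may now depend on $a$. Without symmetry, $u=R\phi$ solves $\widetilde Pu=\kappa|u|^{p-1}u$, where
$$\widetilde P=P+\Big(2a(1-cR^{-2})\partial_\tau-ca^2R^{-4}\partial_{\tilde\varphi}-2ayR^{-2}\partial_s-(ayR^{-2})_s\Big)\partial_{\tilde\varphi}.$$
The local theory of Section 2 applies to $\widetilde P$. In this section $Z$ denotes $T$ or $\partial_{\tilde\varphi}$. Both commute with the equation.

**Lemma 8.1.** *If $\widetilde P\psi=0$, then $\|\psi[\tau]\|\lesssim\|\psi[0]\|$, and*
$$\widetilde E[\psi](\tau)\lesssim\langle\tau\rangle^{-k}\sum_{|\beta|\le k}\|Z^\beta\psi[0]\|^2,\qquad k=1,2.$$

*Proof.* We use [12, Theorem 3.1]. It provides a compact interval $J\subset(r_+,\infty)$ such that, for every $r_1$,
$$\widetilde E[\psi](\tau_2)+\int_{\tau_1}^{\tau_2}\!\!\int_{r\le r_1}\psi^2+\mathbf 1_{r\notin J}|\partial\psi|^2\le C_{r_1}\widetilde E[\psi](\tau_1).\tag{8.1}$$
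The estimate in [12] is formulated on asymptotically flat slices. To transfer it to ours, approximate by compactly supported data and use the $T$-energy identity for large $r$, where $T$ is timelike.

Apply (8.1) to $Z\psi$ as well. Then multiply the equation by $\chi(r)\psi$, with $\chi=1$ on $J$. This bounds the remaining derivatives on $J$ by $Z\psi$ and $\psi$. So the factor $\mathbf 1_{r\notin J}$ can be removed, at the cost of adding $\sum_Z\widetilde E[Z\psi](\tau_1)$ on the right.

Near null infinity we repeat the proof of Proposition 3.2. There
$$\widetilde P-P=\big((2a+O(\sigma^2))\partial_\tau+O(\sigma^4)\partial_{\tilde\varphi}+O(\sigma^2)\partial_\sigma+O(\sigma)\big)\partial_{\tilde\varphi}.$$
In (3.3), the term $2a\partial_\tau\partial_{\tilde\varphi}$ adds $ah\psi_{\tilde\varphi}\psi_\sigma$ to the energy density, $ah'\psi_\tau\psi_{\tilde\varphi}$ to $K_h$, and $a\psi_\tau\psi_{\tilde\varphi}$ to $\mathcal B$. These are absorbed when $b$ is large. The other terms carry positive powers of $\sigma$. After integration by parts they are absorbed in the same way as the errors already present.

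Put $\widetilde E_k[\psi]=\widetilde E[\psi]+\int_\Sigma R^{k-2}\psi_s^2$. For $k=1,2$ we obtain
$$\widetilde E_k(\tau_2)\lesssim\widetilde E_k(\tau_1),\qquad\int_{\tau_1}^\infty\widetilde E_{k-1}[\psi]\,d\tau\lesssim\widetilde E_k[\psi](\tau_1)+\sum_Z\widetilde E[Z\psi](\tau_1).$$
We conclude as in Lemma 4.3. ∎

*Proof of Theorem 3.* For a solution $\tilde u$ on $[0,\tau]$, define
$$X(\tau)=\sup_{\tau'\le\tau}\Big(\sum_{|\beta|\le2}\|Z^\beta\tilde u[\tau']\|+\langle\tau'\rangle^{1/2}\sum_{|\beta|\le1}\widetilde E[Z^\beta\tilde u]^{1/2}+\langle\tau'\rangle\widetilde E[\tilde u]^{1/2}\Big),$$
$$\mathcal F_j=\sum_{|\beta|\le2}\|Z^\beta\widetilde P\tilde u\|_{L^1L^2(I_j\cap[0,\tau])}.$$
Lemma 8.1 and the partition used in Lemma 4.4 give
$$X(\tau)\le C_0\Big(X(0)+\sup_j\langle j\rangle^{11/10}\mathcal F_j\Big).\tag{8.2}$$

Suppose that $X(\tau)\le K$. By (2.3), the $L^6$ norms of $\tilde u$, $Z\tilde u$ and $Z^2\tilde u$ on $I_j$ are at most $C(K)$ times $\langle j\rangle^{-2/3}$, $\langle j\rangle^{-1/3}$ and $1$ respectively. The splitting used in Lemma 3.3 gives
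$$\big\||\tilde u|^{p-1}\big\|_{L^1L^3(I_j)}\le C(K)\langle j\rangle^{-\frac23(2-\alpha)},\qquad\big\||\tilde u|^{p-2}\big\|_{L^1L^6(I_j)}\le C(K)\langle j\rangle^{-\frac23(1-\alpha)}.$$
Each term of $Z^\beta\widetilde P\tilde u$ is bounded by $C|\tilde u|^{p-1}|Z^{\le2}\tilde u|$ or by $C|\tilde u|^{p-2}|Z\tilde u|^2$. Hence
$$\mathcal F_j\le C(K)\langle j\rangle^{-6/5}.\tag{8.3}$$

For the given axisymmetric solution $u$, the same computation with Propositions 4.1 and 5.1 and (6.2) shows that
$$B_0=\sup_j\langle j\rangle^{11/10}\mathcal F_j[u]<\infty.$$
Let $d_0$ bound $X(0)$ for all data near those of $u$, and put $K=2C_0(d_0+B_0+1)$. Choose $j_0$ with $C(K)\langle j_0\rangle^{-1/10}\le1$.

By continuous dependence on the finite interval $[0,j_0+1]$, all data sufficiently close to those of $u$ satisfy $\langle j\rangle^{11/10}\mathcal F_j\le B_0+1$ for $j\le j_0$. For these data, (8.2) and (8.3) show that $X\le K$ implies $X\le K/2$. By continuity, $\tilde u$ is global and $X\le K$ for all time. ∎
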